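\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Near-Logarithmic Approximation for Minimum Planarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimum Planarization asks for a cheapest set of vertices, or of edges, whose
deletion makes a graph planar. For vertex deletion with unit weights,
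polylogarithmic approximation ratios are known in quasi-polynomial time, and in
polynomial time when the maximum degree is small. Whether such a ratio can be
achieved in polynomial time on all graphs has remained open.

We give a deterministic polynomial-time $O(\log n\log\log n)$-approximation for
both vertex and edge deletion, with arbitrary weights and degrees. For unit
weights the ratio is $O(\log\opt\log\log\opt)$. The algorithm rounds the linear
program that asks to hit every Kuratowski subgraph. Its main ingredient is a
separator for the conflicts between the bridges of a short cycle. The separator
comes from a crossing-parity argument and is rebuilt at every step of a recursion.

We also determine the integrality gap of this linear program up to a factor of
$O(\log\log n)$. In particular, if the largest fractional packing of Kuratowski
subgraphs has value $k$, then deleting $O(k\log k\log\log k)$ vertices makes the
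graph planar.
\end{abstract}

\section{Introduction}

Given a graph $G$ with weights on its vertices, \emph{Vertex Planarization} is
the problem of finding a set $S$ of least weight such that $G-S$ is planar. In
\emph{Edge Planarization}, the weights are on the edges and we delete edges.
Both problems are NP-hard~\cite{Yannakakis}. We write $n$ for the number of
vertices and $\opt$ for the optimum value.

Vertex deletion problems are well understood when the target class excludes a
planar minor. The target graphs then have bounded treewidth, and there are
constant-factor approximations for unit weights~\cite{FLMS} and polylogarithmic
ones for general weights~\cite{ALMSZ}. Planar graphs have unbounded treewidth, so
these methods do not apply to planarization.

For Vertex Planarization with unit weights, Kawarabayashi and
Sidiropoulos~\cite{KS17} obtained the ratio $(\log n)^{O(1)}$ in time
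$n^{O(\log n/\log\log n)}$, and the ratio $O(n^\epsilon)$ in time
$n^{O(1/\epsilon)}$. Jansen and W{\l}odarczyk~\cite{JW} replaced $n$ by $\opt$ in
both ratios. For maximum degree $\Delta$, the ratios $O(\Delta^3\log^{3.5}n)$ for
vertices and $O(\Delta^4\log^{3.5}n)$ for edges are achievable in polynomial
time~\cite{KS19}; see the account in~\cite{CMT}. These are the best bounds known
to us. They leave a basic question: is there a polylogarithmic approximation
that runs in polynomial time on every graph?

\smallskip\noindent
\emph{Hitting Kuratowski subgraphs.}
A planarizing set must meet every subdivision of $K_5$ or $K_{3,3}$. In the
natural relaxation, each vertex $v$ receives a length $x_v\ge0$, and every
nonplanar subgraph must have total length at least $1$. We answer the question
by rounding this relaxation.

\begin{theorem*}[Informal]
Weighted Vertex Planarization and weighted Edge Planarization have deterministic
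polynomial-time $O(\log n\log\log n)$-approximation algorithms. For unit weights,
$n$ may be replaced by $\opt$.
\end{theorem*}

The ratio improves on the earlier ones even for graphs of bounded degree.

\smallskip\noindent
\emph{Fractional packings.}
The rounding also bounds the planarization number in terms of the largest
fractional packing of Kuratowski subgraphs. Graphs of large girth show that a
logarithmic loss is necessary, so the analysis is tight up to the $\log\log$
factor.

\smallskip\noindent
\emph{Technical contribution.}
Our approach resembles an idea of Banik, Raman, and Ray~\cite{BRR}, who used it to analyse
local search for geometric packing and covering. They draw an auxiliary graph,
which need not be planar, inside a family of regions. The parity of crossings
between independent curves then yields a separator. Instead of recursing on this
graph, they construct a new auxiliary graph for every subproblem. Our proof has analogues of both
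steps, but uses none of their theorems.

Our auxiliary graph records which parts of $G$ must lie on the same side of a
cycle and which must lie on opposite sides. We trace its paths inside the convex
hulls of attachment sets. Crossing parity shows that every connected piece of a
distance layer has small diameter. Such a piece can be assigned to the two sides
consistently, since otherwise we find a short nonplanar subgraph. Separating the
layers costs only a constant times the fractional cost.

The recursion adds one short path at a time, as in a classical planarity test,
and may have linear depth. Two properties make this harmless. The current cycle
always stays short, so errors in length do not accumulate. Also, a vertex pays for
a cut only when the fractional cost of the part containing it drops by half.

\subsection{Related Work}
Chuzhoy, Makarychev, and Sidiropoulos~\cite{CMS} and Chekuri and
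Sidiropoulos~\cite{CS} gave earlier approximations for graphs of bounded degree.
Planarizing sets are an ingredient of approximation algorithms for the crossing
number~\cite{CMS,CMT}. Vertex Planarization with unit weights can be solved
exactly in time $2^{O(\opt\log\opt)}n$~\cite{JLS}. Nonplanar minors do not have
the Erd\H{o}s--P\'osa property~\cite{RS}, but Liu~\cite{Liu} proved a
half-integral version of it.

Several of our tools are classical. Testing planarity through cycles and their
bridges goes back to Auslander and Parter~\cite{AP} and to Demoucron, Malgrange,
and Pertuiset~\cite{DMP}. Region growing is due to Leighton and Rao~\cite{LR} and
Garg, Vazirani, and Yannakakis~\cite{GVY}, and we use Seymour's
refinement~\cite{Seymour}. Plotkin, Rao, and Smith~\cite{PRS} also alternate
between removing short connected subgraphs and making sparse cuts.

Cutting along distance layers comes from Klein, Plotkin, and Rao~\cite{KPR}.
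Lemma~\ref{lem:layers} is related to the layering arguments of Chepoi et
al.~\cite{Chepoi} for $K_{2,r}$-minor-free graphs and of Lee~\cite{Lee} for string
graphs. The cuts in Section~\ref{sec:cut} become finer near a layer boundary, as
in Whitney-type decompositions~\cite{LN}. Using a rounding algorithm in place of
a separation oracle follows Carr et al.~\cite{CFLP}.

\section{Preliminaries}

Graphs are finite and simple. Every vertex $v$ has a rational \emph{length}
$x_v\in[0,1]$ and a rational \emph{weight} $w_v$. For a vertex set or a subgraph
$H$, we write $x(H)$, $w(H)$, and $\vol(H)$ for the sums of $x_v$, $w_v$, and
$w_vx_v$ over its vertices. The distance $d_H(u,v)$ is the least length of a
$u$--$v$ path in $H$, \emph{counting both ends}. In particular $d_H(u,u)=x_u$. The
diameter of $H$ is the maximum of $d_H$. A \emph{light obstruction} is a nonplanar
subgraph $H$ with $x(H)<1$.

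Let $Z$ be a chordless cycle in a graph $W$. A \emph{bridge} of $Z$ is the vertex
set $U$ of a component of $W-Z$. Its neighbours on $Z$ are its
\emph{attachments}, and $N(U)$ is the set of them. We say that $W$ is
\emph{$Z$-flat} if it can be drawn without crossings in a closed disk bounded by
$Z$.

\begin{definition}[Overlap]
Two sets $M,M'\subseteq V(Z)$ \emph{overlap} if they share three vertices, or if
there are four distinct vertices $a,b,a',b'$ in this order on $Z$ with $a,a'\in M$
and $b,b'\in M'$. Two bridges overlap if their attachment sets do.
\end{definition}

Overlap is preserved when the sets grow, and it is always witnessed by subsets of
size at most three. The following facts are standard; see~\cite{AP}
and~\cite[Chapter~10]{BM}.

\begin{lemma}[Bridges]\label{lem:bridges}
\begin{enumerate}[(i)]
\item In a plane drawing of $W$, overlapping bridges lie on different sides of $Z$.
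\item $W$ is $Z$-flat if and only if $W[Z\cup U]$ is planar for every bridge $U$
and no two bridges overlap.
\end{enumerate}
\end{lemma}

Place the vertices of $Z$ on a circle in their cyclic order. For
$M\subseteq V(Z)$ with $|M|\ge2$, let $R(M)$ be the relative interior of the
convex hull of $M$. This region lies in the open disk.

\begin{lemma}[Convex regions]\label{lem:convex}
$R(M)$ and $R(M')$ intersect if and only if $M$ and $M'$ overlap or are the same
two-element set.
\end{lemma}

\begin{proof}
Three common vertices give a common open triangle. Suppose a chord of $M$ crosses
a chord of $M'$. Near the crossing point, each region contains either its chord or
an open half-disk bounded by that chord, so the regions meet.

Now suppose the sets do not overlap. Then $M$ lies on a closed arc between two
consecutive vertices $a,b$ of $M'$. Indeed, if some $p\in M$ is not in $M'$, take
the arc containing $p$. Otherwise $M$ consists of two consecutive vertices of
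$M'$. The line $ab$ weakly separates the two hulls, and a region meets this line
only if its set is $\{a,b\}$.
\end{proof}

The Hanani--Tutte theorem~\cite{Hanani,Tutte} states that in every
general-position drawing of a nonplanar graph, some two independent edges cross an
odd number of times. We use the following consequence. If the edges of $K_{3,3}$
are mapped to arbitrary polygonal curves joining the images of their ends, then
the curves of some two independent edges intersect. Otherwise these curves would
be at positive distance. A small perturbation, followed by the removal of loops,
would then give a drawing contradicting the theorem.

\section{Main Results}

Put $L(t)=\log_2(t+4)\cdot\log_2\log_2(t+4)$. All implicit constants are absolute.

\begin{restatable}[Rounding]{theorem}{Rounding}\label{thm:round}
Let $G$ have lengths $x_v\in[0,1]$ and weights $w_v\ge1$, and put
$\Lambda=\vol(G)$. A deterministic polynomial-time algorithm finds either a light
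obstruction, or a set $S$ of vertices of positive length such that $G-S$ is planar
and $w(S)=O(\Lambda L(\Lambda))$.
\end{restatable}

\begin{restatable}[Planarization]{theorem}{Approx}\label{thm:approx}
Vertex Planarization and Edge Planarization with positive integer weights have
deterministic polynomial-time approximation algorithms with ratio
$O(L(\min\{n,\opt\}))$.
\end{restatable}

Let $\tau(G)$ be the least size of a planarizing vertex set. Let $\tau^*(G)$ be
the largest total value that can be assigned, nonnegatively, to the Kuratowski
subgraphs of $G$ so that each vertex carries total value at most $1$.

\begin{restatable}[Fractional packings]{theorem}{Gap}\label{thm:gap}
Every graph satisfies $\tau=O(\tau^*L(\tau^*))$. For infinitely many $n$, there is
an $n$-vertex graph with $\tau/\tau^*=\Omega(\log n)$. Both statements also hold
with edges in place of vertices.
\end{restatable}

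\begin{remark}[Undeletable vertices]
The rounding never deletes a vertex of length zero. We may therefore forbid the
deletion of any chosen vertices. This is how edge deletion is handled.
\end{remark}

\section{Conflict Separators}\label{sec:sep}

Throughout this section, $Z$ is a chordless cycle in a graph $W$, and each of its
bridges $U_1,\dots,U_k$ induces a subgraph of diameter at most $D$, where $D>0$.
We show that a cheap deletion allows the bridges to be distributed between the two
sides of $Z$.

\subsection{The conflict graph}

For $u,u'\in U_i$, write $d(u,u')$ for their distance in $W[U_i]$. For
$s\in N(U_i)$, let $d(u,s)$ be the least value of $d(u,y)$ over neighbours
$y\in U_i$ of $s$. Put $N(u,r)=\{s\in N(U_i):d(u,s)\le r\}$.

\begin{definition}[Conflict graph]
The graph $\Gamma$ has vertex set $U_1\cup\dots\cup U_k$ and two kinds of edges.
Distinct vertices $u,u'$ in the same bridge are joined by a \emph{positive} edge
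of length $d(u,u')$. Vertices $u,u'$ in distinct overlapping bridges are joined by
a \emph{negative} edge of length
\[
\min\{r+r':N(u,r)\text{ and }N(u',r')\text{ overlap}\}.
\]
\end{definition}

Every edge has length at most $2D$, and $\Gamma$ can be computed in polynomial
time. We write $\dist$ for its shortest-path distance with these edge lengths.

\begin{lemma}[Odd walks]\label{lem:odd}
From a closed walk in $\Gamma$ of length $\ell$ with an odd number of negative
edges, we can compute a nonplanar subgraph of $W$ of length at most $x(Z)+3\ell$.
\end{lemma}

\begin{proof}
Start with $Z$. For each positive edge $uu'$ of the walk, add a shortest $u$--$u'$
path in its bridge. For each negative edge $uu'$, of length $r+r'$, choose
overlapping subsets of $N(u,r)$ and $N(u',r')$ of size at most three. Add shortest
paths from $u$ to the first subset and from $u'$ to the second, within their
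respective bridges. The added vertices have total length at most $3\ell$.

In a plane drawing of the result, the ends of each positive edge would lie on the
same side of $Z$. The ends of each negative edge would lie on different sides, by
Lemma~\ref{lem:bridges}(i) applied to $Z$ and the paths added for that edge. A
closed walk cannot change sides an odd number of times.
\end{proof}

\subsection{Layers of small diameter}

Choose a root in every component of $\Gamma$, and let $f(u)$ be the distance from
$u$ to the root of its component.

\begin{lemma}[Layer diameter]\label{lem:layers}
Suppose that $\Gamma[Y]$ is connected and $f(Y)\subseteq[t,t+h]$. Then
$\dist(y,y')<4h+50D$ for all $y,y'\in Y$.
\end{lemma}

\begin{proof}
The claim is clear if $t<6D$, by passing through the root. It is also clear if the
component of $\Gamma$ containing $Y$ is a single bridge. Assume neither holds.
Then every bridge in this component overlaps another one, and so has at least two
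attachments.

For $u\in U_i$ in this component, put $R_u=R(N(U_i))$ and fix a point
$p_u\in R_u$. By Lemma~\ref{lem:convex}, adjacent vertices of $\Gamma$ have
intersecting regions. A walk from $u$ to $v$ can therefore be traced by a
polygonal curve from $p_u$ to $p_v$ inside the regions of its vertices.
Conversely,
\begin{equation}\label{eq:meet}
R_u\cap R_v\ne\varnothing\quad\Longrightarrow\quad\dist(u,v)\le4D.
\end{equation}
Indeed, the two bridges are equal, or overlap, or have the same two attachments.
In the last case they both overlap a common third bridge.

Put $E=2h+24D$. We claim that $Y$ has no three vertices $y_1,y_2,y_3$ at pairwise
distance at least $E$. Suppose it does. Follow a shortest path from $y_i$ to the
root, and let $m_i$ be its first vertex with $f(m_i)\le t-6D$. Then
$f(m_i)>t-8D$. Let $P_i^-$ be the part of this path from $m_i$ to the root. Let
$P_i^+$ be the walk that returns from $m_i$ to $y_i$ along the path and then
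continues to $y_1$ inside $Y$.

Let $i\ne j$, and suppose that $z\in P_i^+$ and $z'\in P_j^-$ satisfy
$\dist(z,z')\le4D$. Then $f(z)\le t-2D$, so $z\notin Y$. Hence $z$ lies on the
path between $y_i$ and $m_i$, which gives $f(z)>t-8D$ and $\dist(y_i,z)<h+8D$.
Next, $f(z')>t-12D$, so $\dist(z',y_j)<h+12D$. Adding up gives
$\dist(y_i,y_j)<E$, a contradiction. By~\eqref{eq:meet}, the regions along $P_i^+$
are therefore disjoint from the regions along $P_j^-$.

We now map $K_{3,3}$ into the plane. One class is $p_{m_1},p_{m_2},p_{m_3}$. The
other consists of $p_{y_1}$, the point of the root, and a point $q$ outside the
disk. Six edges are the curves tracing the walks $P_i^+$ and $P_i^-$. The edge
from $p_{m_i}$ to $q$ runs straight through $R_{m_i}$ to an attachment and then
stays outside the disk. Since $m_i$ lies on both $P_i^+$ and $P_i^-$, no two
independent edges meet. This contradicts the Hanani--Tutte theorem and proves the
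claim.

Finally, suppose $y_1,y_3\in Y$ have distance at least $2E+2D=4h+50D$. On a path
from $y_1$ to $y_3$ in $\Gamma[Y]$, let $y_2$ be the first vertex at distance at
least $E$ from $y_1$. That distance is less than $E+2D$, so $\dist(y_2,y_3)>E$,
contrary to the claim.
\end{proof}

\subsection{A separator of constant cost}\label{sec:cut}

Put $h=36D$. For $\theta\in[0,h)$, call the numbers in $\theta+h\mathbb Z$
\emph{thresholds}. A \emph{layer} is the set of vertices whose $f$-values lie
between two consecutive thresholds. Let $g(u)$ be the distance from $f(u)$ to the
nearest threshold. We consider only \emph{generic} $\theta$, for which $g(u)>0$
and $g(u)\ne d(u,s)$ for all $u$ and $s$. This excludes finitely many values.

Deleting the vertices near thresholds is not enough, because the remaining parts
of different layers may still overlap. We therefore also cut where $g$ passes the
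distance to one of the three nearest attachments. Put $d_0(u)=0$. For $j=1,2,3$,
let $d_j(u)$ be the least $r$ with $|N(u,r)|\ge j$, or $\infty$ if there is none.
Define
\[
S_\theta=\bigl\{u:\ |g(u)-d_j(u)|<3x_u\text{ for some }j\in\{0,1,2,3\}\bigr\},
\qquad
M(u)=\{s:d(u,s)<g(u)\}.
\]
Here $s$ ranges over the attachments of the bridge $U_i$ containing $u$.

\begin{lemma}[Local attachments]\label{lem:local}
Let $Q$ be a bridge of $Z$ in $W-S_\theta$.
\begin{enumerate}[(i)]
\item $Q$ lies in a single layer.
\item $N(Q)\subseteq\bigcup_{u\in Q}M(u)$.
\item The number $\min\{3,|M(u)|\}$ has the same value $\kappa$ for all $u\in Q$,
and $|M(u)\cap M(u')|\ge\kappa$ whenever $u,u'\in Q$ are adjacent in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u,u'\in Q$ be adjacent in $W$, and put $\sigma=x_u+x_{u'}$. Each of the
functions $f$, $g$, and $d_j$ (when finite) changes by at most $\sigma$ between
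$u$ and $u'$. If a threshold separated $f(u)$ from $f(u')$, then
$g(u)+g(u')\le\sigma$. This is impossible, since $g(u)+g(u')$ is positive and at
least $3\sigma$. This proves (i).

If $u\in Q$ is adjacent to $s\in V(Z)$, then $d(u,s)=x_u<g(u)$, which proves (ii).

For (iii), suppose $g-d_j$ has opposite signs at $u$ and $u'$. Its two values then
differ by a positive amount that is at least $3\sigma$, but they differ by at most
$2\sigma$. So the signs agree. Since $|M(u)|\ge j$ exactly when $d_j(u)<g(u)$, the
number $\kappa$ is constant on $Q$. Now assume $x_u\le x_{u'}$, and let $s$ be one
of the $\kappa$ attachments nearest to $u'$. Then $s\in M(u')$ and
\[
d(u,s)\le x_u+d_\kappa(u')\le x_u+g(u')-3x_{u'}\le g(u)+2x_u-2x_{u'}\le g(u).
\]
As $\theta$ is generic, $s\in M(u)$.
\end{proof}

\begin{lemma}[Overlap stays in a layer]\label{lem:overlap}
Let $Q\subseteq U_i$ and $Q'\subseteq U_j$, where $i\ne j$, be overlapping bridges
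of $Z$ in $W-S_\theta$. Then $Q$ and $Q'$ lie in the same layer and are joined by
a negative edge.
\end{lemma}

\begin{proof}
Since $|N(Q)|\ge2$, Lemma~\ref{lem:local} gives $\kappa\ge2$ for $Q$. Put
$A(Q)=\bigcup_{u\in Q}R(M(u))$. If $\kappa=2$, all the sets $M(u)$ coincide and
$A(Q)$ is an open chord. If $\kappa=3$, the regions of adjacent vertices share an
open triangle. In both cases $A(Q)$ is polygonally connected. By
Lemma~\ref{lem:local}(ii), we can draw a tree whose leaves are the vertices of
$N(Q)$ and which otherwise lies in $A(Q)$. The same holds for $Q'$.

By Lemma~\ref{lem:bridges}(i), these two trees meet in the open disk. Hence
$R(M(u))$ meets $R(M(u'))$ for some $u\in Q$ and $u'\in Q'$. If $M(u)$ and $M(u')$
were the same two-element set, that set would contain both $N(Q)$ and $N(Q')$,
which then could not overlap. So $M(u)$ and $M(u')$ overlap, by
Lemma~\ref{lem:convex}. The negative edge $uu'$ thus has length less than
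$g(u)+g(u')$. It follows that no threshold separates $f(u)$ from $f(u')$.
\end{proof}

\begin{theorem}[Conflict separator]\label{thm:sep}
Let at most two of the bridges $U_i$ be declared \emph{protected}, and let $V'$ be
the union of the others. In polynomial time we can find one of the following:
\begin{enumerate}[(a)]
\item a nonplanar subgraph of $W$ of length at most $x(Z)+1200D$;
\item a set $S\subseteq V'$ of vertices of positive length with
$w(S)\le3\vol(V')/D$, and a two-colouring of the bridges of $Z$ in $W-S$ in which
overlapping bridges contained in different sets $U_i$ have different colours.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\theta$ uniformly at random. For fixed $u$ and $j$, the inequality
$|g(u)-d_j(u)|<3x_u$ holds for a set of $\theta$ of measure at most $12x_u$. Thus
$\Pr[u\in S_\theta]\le48x_u/h$.

On a protected bridge, $f$ varies by at most $D$. So with probability at least
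$1-2\cdot9D/h=1/2$, every protected vertex has $g(u)\ge4D$. No protected vertex
then lies in $S_\theta$, because $x_u\le D$ and each $d_j(u)$ is at most $D$ or
infinite. Conditioning on this event shows that some generic $\theta$ satisfies
$S_\theta\subseteq V'$ and $w(S_\theta)\le96\vol(V')/h\le3\vol(V')/D$. The set
$S_\theta$ changes at only polynomially many values of $\theta$, so we find such a
$\theta$ by enumeration. Put $S=S_\theta$.

For each layer and each component $Y$ of the subgraph of $\Gamma$ that it induces,
fix $y_0\in Y$. Colour each $y\in Y$ by the parity of the number of negative edges
on a fixed shortest $y_0$--$y$ path in $\Gamma$. Suppose that $\Gamma[Y]$ has a
positive edge with differently coloured ends, or a negative edge with equally
coloured ends. With the two shortest paths, this edge forms a closed walk with an
odd number of negative edges. By Lemma~\ref{lem:layers}, its length is at most
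$2(4h+50D)+2D=390D$. Lemma~\ref{lem:odd} then gives~(a).

Otherwise every bridge of $Z$ in $W-S$ is monochromatic, by
Lemma~\ref{lem:local}(i), and Lemma~\ref{lem:overlap} gives~(b).
\end{proof}

\begin{corollary}[Gluing]\label{cor:glue}
Let $S$ be as in~(b), and let $\hat S\supseteq S$ be disjoint from $Z$. If
$W[Z\cup U_i]-\hat S$ is $Z$-flat for every $i$, then $W-\hat S$ is planar.
\end{corollary}

\begin{proof}
Each bridge of $Z$ in $W-\hat S$ inherits a colour, and forms a planar graph with
$Z$. Two bridges of the same colour do not overlap. This follows from~(b) if they
lie in different sets $U_i$, and from flatness if they lie in the same one. By
Lemma~\ref{lem:bridges}(ii), we can draw one colour inside $Z$ and the other
outside.
\end{proof}

\section{Rounding by Adaptive Recursion}

Fix $G$, $x$, $w$, and $\Lambda$ as in Theorem~\ref{thm:round}, and put
$\delta=10^{-4}$. First delete all vertices with $x_v>\delta$, at cost at most
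$\Lambda/\delta$. Then subdivide every edge by a vertex of length $0$ and weight
$1$. Subdividing changes neither planarity nor lengths, and the new vertices will
never be deleted. We call the resulting graph $G$ again.

Every edge of $G$ now has an end of degree two. Consequently, every subgraph of
minimum degree at least two is induced. In particular, every cycle is chordless.

\subsection{Restoring small diameter}

The next lemma is Seymour's region-growing argument~\cite{Seymour}, adapted to
vertex lengths.

\begin{lemma}[Splitting]\label{lem:split}
Let $H$ be a connected subgraph of $G$ with diameter greater than $3\delta$, and
put $T=\vol(H)$. In polynomial time we can find $X\subseteq V(H)$ and a nonempty
set $S_X\subseteq X$ of vertices of positive length such that no edge of $H$ joins
$X\setminus S_X$ to $V(H)\setminus X$, and
\[
\delta/2\le\vol(X)\le T/2,\qquad
w(S_X)\le\gamma\vol(X)\ln\frac{T}{\vol(X)},
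\]
where $\gamma=O(\log_2\log_2(\Lambda+4))$.
\end{lemma}

\begin{proof}
Choose $c,c'$ with $d_H(c,c')>3\delta$. For $\rho\in[\delta/2,\delta]$, put
\[
X(\rho)=\{y:d_H(c,y)-x_y\le\rho\},\qquad
S(\rho)=\{y\in X(\rho):d_H(c,y)>\rho\}.
\]
Since all lengths are at most $\delta$, the set $X(\delta)$ is disjoint from the
corresponding set for $c'$. After swapping $c$ and $c'$ if necessary, we have
$\vol(X(\delta))\le T/2$. Every neighbour of $X(\rho)\setminus S(\rho)$ lies in
$X(\rho)$. In particular, $S(\rho)$ is nonempty.

Let
\[
F(\rho)=\sum_y w_y\,\bigl|[d_H(c,y)-x_y,\,d_H(c,y)]\cap[0,\rho]\bigr|.
\]
This function is continuous and piecewise linear, with derivative $w(S(\rho))$
away from its breakpoints. We have $F(\rho)\le\vol(X(\rho))\le T/2$. The intervals
belonging to a shortest $c$--$c'$ path cover $[0,\rho]$, and weights are at least
$1$, so $F(\rho)\ge\delta/2$.

Therefore $\ln\ln(T/F(\rho))$ decreases by at most $\ln\log_2(2\Lambda/\delta)$ on
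$[\delta/2,\delta]$. Differentiating, we find a $\rho$ with
\[
w(S(\rho))\le\frac2\delta\,\ln\log_2\frac{2\Lambda}{\delta}\cdot
F(\rho)\ln\frac{T}{F(\rho)}.
\]
The function $z\ln(eT/z)$ increases on $(0,T]$, and it is at most $3z\ln(T/z)$ for
$z\le T/2$. We may thus replace $F(\rho)$ by $\vol(X(\rho))$ at the loss of a
factor $3$. There are only $O(|V(H)|)$ distinct pairs $(X(\rho),S(\rho))$ to try.
\end{proof}

To \emph{split} a graph, we apply Lemma~\ref{lem:split} to a component and delete
$S_X$, repeating until every component has diameter at most $3\delta$.

\subsection{Tasks with short frames}

\begin{definition}[Task]
A \emph{task} is a pair $(Z,U)$, where $G[U]$ is connected and has diameter at
most $3\delta$. The \emph{frame} $Z$ is a subgraph of $G$ disjoint from $U$. It
either has at most one vertex or is a cycle with $x(Z)\le12\delta$. A set
$S\subseteq U$ \emph{solves} the task if $G[Z\cup U]-S$ is planar and, when $Z$ is
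a cycle, is $Z$-flat.
\end{definition}

Flatness is stronger than planarity. Because $U$ has small diameter, a short
violation of flatness still gives a short nonplanar subgraph of $G$.

\begin{lemma}[Flatness obstructions]\label{lem:flat}
Let $(Z,U)$ be a task whose frame is a cycle. Given a graph $H$ with
$Z\subseteq H\subseteq G[Z\cup U]$ that is not $Z$-flat, we can compute a
nonplanar subgraph of $G$ of length at most $x(H)+3\delta$.
\end{lemma}

\begin{proof}
If $H$ is nonplanar, return it. Otherwise two bridges of $Z$ in $H$ overlap, by
Lemma~\ref{lem:bridges}(ii). Add a shortest path in $G[U]$ between them. A plane
drawing of the result would place the two bridges on the same side of $Z$,
contrary to Lemma~\ref{lem:bridges}(i).
\end{proof}

\begin{lemma}[Recursive step]\label{lem:step}
Given a task $(Z,U)$, we can find in polynomial time either a light obstruction or
all of the following:
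\begin{enumerate}[(i)]
\item a nonempty set $J\subseteq U$, together with the set $S'$ deleted by
splitting $G[U\setminus J]$ and the resulting components $U_1,\dots,U_k$;
\item tasks $(Z_i,U_i)$ for $1\le i\le k$;
\item a set $S''\subseteq U$ of vertices of positive length with
\[
w(S'')\le\frac1\delta\sum_{i:\,\vol(U_i)\le\vol(U)/2}\vol(U_i).
\]
\end{enumerate}
If $S_i$ solves $(Z_i,U_i)$ for every $i$, then
$S=S'\cup S''\cup\bigcup_iS_i$ solves $(Z,U)$.
\end{lemma}

\begin{proof}
In the first two cases below, $U$ has at most one neighbour on $Z$. It then
suffices to make $U$, together with that neighbour, induce a planar graph.

\smallskip\noindent
\emph{Case 1: at most one edge joins $U$ to $Z$.}
Choose $a\in U$, taking the end of that edge if it exists. Put $J=\{a\}$ and
$S''=\varnothing$, and let every $Z_i$ be the single vertex $a$. Then $G[U]-S$
consists of planar graphs sharing only $a$. It is planar, and it remains so when a
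pendant edge is added.

\smallskip\noindent
\emph{Case 2: at least two edges join $U$ to $Z$, all ending at the same vertex
$a\in Z$.}
Let $J$ be the vertex set of a shortest path in $G[U]$ between two distinct
neighbours of $a$. With $a$, this path forms a cycle $C$ of length at most
$4\delta$. Put $Z_i=C$ for every $i$. Apply Theorem~\ref{thm:sep} to $C$ in
$W=G[U\cup\{a\}]-S'$, with $D=8\delta$, protecting a set $U_i$ of largest volume.
Outcome~(a) is a light obstruction. In outcome~(b) we take the separator as $S''$.
It satisfies~(iii), and $W-S$ is planar by Corollary~\ref{cor:glue}.

\smallskip\noindent
\emph{Case 3: $U$ has at least two neighbours on $Z$.}
Now $Z$ is a cycle. Measure each arc of $Z$ by its length, counting its two end
vertices by half. The attachments of $U$ divide $Z$ into gaps whose measures sum
to $x(Z)$. We choose distinct attachments $a,b$, dividing $Z$ into arcs $A$ and
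$B$, so that
\begin{itemize}
\item $A$ has measure at most $\frac23x(Z)$, and
\item $B$ has measure at most $\frac23x(Z)$ or has no attachment in its interior.
\end{itemize}
If some gap has measure at least $x(Z)/3$, take it as $B$. Otherwise form $B$ by
adding consecutive gaps until their total first reaches $x(Z)/3$.

Let $P$ be an $a$--$b$ path whose interior $J$ is a nonempty path in $G[U]$ of
length at most $3\delta$. Put $C=P\cup A$ and $C'=P\cup B$. Then
$x(C)\le8\delta+\delta+3\delta=12\delta$. The same bound holds for $C'$ if $B$ has
an interior attachment. The graph $Z\cup P$ is induced in $G$.

Call $U_i$ \emph{outer} if it has a neighbour in the interior of $B$. Put $Z_i=C'$
if $U_i$ is outer, and $Z_i=C$ otherwise. Each $(Z_i,U_i)$ is a task. We check two
conditions.
\begin{itemize}
\item[($\alpha$)] No outer $U_i$ has a neighbour in the interior of $A$.
\item[($\beta$)] No two outer sets have overlapping attachments on $C'$.
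\end{itemize}
If ($\alpha$) fails, there is a path through $U_i$, with interior of length at most
$3\delta$, whose ends alternate with $a,b$ on $Z$. Its union with $Z\cup P$ is not
$Z$-flat. If ($\beta$) fails, then in each of the two sets connect the at most
three attachments witnessing the overlap to an interior vertex of $B$. This uses
length at most $12\delta$ in each set. In a drawing inside $Z$, both of these
connected subgraphs would have to lie in the disk bounded by $C'$, which is
impossible. In either event, Lemma~\ref{lem:flat} gives a light obstruction. So we
may assume ($\alpha$) and ($\beta$).

Form $W$ from $G[Z\cup U]-S'$ by adding a vertex $o$ of length zero adjacent to
every vertex of $Z$. The bridges of $C$ in $W$ are the sets $U_i$ that are not
outer, and one further bridge $O$. This bridge consists of $o$, the interior of
$B$, and all outer sets. Every vertex of $O$ is within distance $4\delta$ of $o$
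in $W[O]$. Apply Theorem~\ref{thm:sep} to $C$ in $W$ with $D=8\delta$. Protect
$O$, and also a set $U_i$ of largest volume if that set is not outer.

Suppose we obtain a nonplanar subgraph $H$ of $W$. Then $Z\cup(H-o)$ is not
$Z$-flat, since otherwise $o$ could be added outside the disk.
Lemma~\ref{lem:flat} gives a nonplanar subgraph of $G$ of length at most
\[
x(Z)+x(C)+9600\delta+3\delta\le9627\delta<1.
\]

Otherwise take the separator as $S''$, which satisfies~(iii). We verify the
hypothesis of Corollary~\ref{cor:glue}. For a set $U_i$ that is not outer, it
holds because $S_i$ solves $(C,U_i)$. For $O$, embed $Z\cup P$ in the sphere, with
its three faces bounded by $Z$, $C'$, and $C$. Put $o$ in the first face. By
($\alpha$), ($\beta$), the solutions of the outer tasks, and
Lemma~\ref{lem:bridges}(ii), everything that remains of the outer sets can be
drawn in the second face. The third face stays empty, so $W[C\cup O]-S$ is
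$C$-flat.

Hence $W-S$ is planar. In a plane drawing of it, each bridge of $Z$ in
$G[Z\cup U]-S$ lies in a face of the wheel formed by $Z$ and $o$. The bridges in
the face bounded by $Z$ do not overlap one another. A bridge in any other face has
all its attachments on one edge of $Z$, and so overlaps nothing. By
Lemma~\ref{lem:bridges}(ii), $G[Z\cup U]-S$ is $Z$-flat.
\end{proof}

\paragraph{The algorithm.}
Split $G$, and create the task $(\varnothing,U)$ for each resulting component.
Process a task with $\vol(U)>\delta$ by Lemma~\ref{lem:step}, and recurse on its
subtasks. A task with $\vol(U)\le\delta$ has $x(Z\cup U)\le13\delta$. Either the
empty set solves it, or we obtain a light obstruction, directly or by
Lemma~\ref{lem:flat}. We stop as soon as a light obstruction is found. If none is
found, we return the union of all deleted sets.

The vertices of $S''$ are not removed from the subtasks. Keeping them preserves
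the diameter bounds, and Lemma~\ref{lem:step} allows it.

\Rounding*

\begin{proof}
The sets $J$ of different tasks are nonempty and disjoint, so the algorithm runs
in polynomial time. If it finds no light obstruction, induction using
Lemma~\ref{lem:step} shows that it returns a planarizing set. Only vertices of
positive length are deleted.

It remains to bound the cost. As the algorithm proceeds, the components containing
a fixed vertex $y$ form a decreasing sequence of sets.

When Lemma~\ref{lem:split} is applied, charge $\gamma w_yx_y\ln(T/\vol(X))$ to each
$y\in X$. Afterwards, either $y$ leaves the recursion or all later components
containing it lie in $X$. The successive charges to $y$ therefore have
\[
\Lambda\ge T_1\ge\vol(X_1)\ge T_2\ge\vol(X_2)\ge\dots\ge\delta/2.
\]
They sum to at most $\gamma w_yx_y\ln(2\Lambda/\delta)$.

For each set $S''$, charge $w_yx_y/\delta$ to every vertex $y$ lying in a set $U_i$
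with $\vol(U_i)\le\vol(U)/2$. This happens only while $\vol(U)>\delta$. So $y$
receives at most $1+\log_2(\Lambda/\delta)$ such charges.

If $\Lambda\le\delta$, there are no charges. Otherwise, summing over $y$ and adding
the initial cost $\Lambda/\delta$ gives $O(\Lambda L(\Lambda))$.
\end{proof}

\section{Weighted problems}

Let $I\subseteq V(G)$ be the set of vertices that may be deleted. For Vertex
Planarization, $I=V(G)$. For Edge Planarization, subdivide each edge, give the new
vertex the weight of that edge, and let $I$ consist of the new vertices. The other
vertices receive weight $1$. In both cases $|I|\le n^2$. The relaxation is
\[
\begin{array}{ll}
\text{minimize} & \sum_v w_vx_v,\\[0.3em]
\text{subject to} & x(H)\ge1\quad\text{for every nonplanar subgraph }H,\\
& 0\le x_v\le1\ \text{ for }v\in I,\qquad x_v=0\ \text{ for }v\notin I.
\end{array}
\]
We do not need to solve it, because the rounding algorithm supplies a violated
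constraint whenever it fails.

\Approx*

\begin{proof}
We may assume that $G$ is nonplanar. For an integer $\lambda\ge1$, let $K_\lambda$
be the set of feasible $x$ with $\sum_vw_vx_v\le\lambda$. Given a separation
oracle, the ellipsoid method decides in polynomial time whether such a rational
polytope is empty~\cite{GLS}. We answer its queries as follows.

If the query $x$ violates the budget or a bound on a variable, return that
constraint. Otherwise apply Theorem~\ref{thm:round}. If $\lambda\le|I|$, use the
weights $w$. If $\lambda>|I|$, use the weights $w'_v=1+|I|w_v/\lambda$, whose total
volume is at most $2|I|$. A light obstruction is a violated constraint, and we
return it. If we obtain a planarizing set $S$ instead, we stop. Then
$S\subseteq I$. In the first case, $w(S)=O(\lambda L(\lambda))$. In the second,
\[
w(S)\le\frac{\lambda}{|I|}\,w'(S)=O(\lambda L(|I|)).
\]

Thus each run either proves that $K_\lambda$ is empty or finds a solution of weight
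$O(\lambda L(\min\{|I|,\lambda\}))$. Try $\lambda=1,2,4,\dots$ in turn. Since
$K_\lambda$ is nonempty for $\lambda\ge\opt$, the first successful run has
$\lambda<2\opt$. Finally, $L(n^2)=O(L(n))$.
\end{proof}

\section{Fractional packings}

\Gap*

\begin{proof}
By Kuratowski's theorem and linear programming duality, $\tau^*$ is the value of
the relaxation with unit weights. An optimal solution has no light obstruction, so
Theorem~\ref{thm:round} gives the upper bound, for vertices and for edges.

For infinitely many $n$, there is a $4$-regular graph on $n$ vertices with girth
$\ell\ge6$ and $\ell=\Omega(\log n)$~\cite{ES}. Every nonplanar subgraph contains a
cycle, so the constant length $1/\ell$ is feasible. This gives $\tau^*\le n/\ell$
for vertices and $\tau^*\le2n/\ell$ for edges. By Euler's formula, a planar
subgraph has at most $3n/2$ of the $2n$ edges. We must therefore delete at least
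$n/2$ edges, or at least $n/8$ vertices.
\end{proof}

\section{Conclusion}

Vertex and edge planarization can be approximated within $O(\log n\log\log n)$ in
polynomial time, for all degrees and weights. Crossing parity gives a conflict
separator at constant cost, and rebuilding it for each short frame costs
$O(\log n)$ in total. The additional $\log\log n$ factor comes only from restoring
small diameters.

We do not know whether that factor is necessary. We also leave open whether
unit-weight Vertex Planarization has a constant-factor approximation;
Theorem~\ref{thm:gap} shows that this would require a stronger lower bound than
the relaxation used here. Another question is whether the corresponding
relaxation has a polylogarithmic gap for every finite family of excluded minors.

\paragraph{Use of generative AI.}
This paper was written by an AI system. Its proofs have not been independently
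refereed.

\end{document}
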